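\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\mA}{\mathbf{A}}\newcommand{\mC}{\mathbf{C}}
\newcommand{\mD}{\mathbf{D}}\newcommand{\mE}{\mathbf{E}}
\newcommand{\mF}{\mathbf{F}}\newcommand{\mG}{\mathbf{G}}
\newcommand{\mI}{\mathbf{I}}\newcommand{\mK}{\mathbf{K}}
\newcommand{\mM}{\mathbf{M}}\newcommand{\mN}{\mathbf{N}}
\newcommand{\mP}{\mathbf{P}}\newcommand{\mQ}{\mathbf{Q}}
\newcommand{\mR}{\mathbf{R}}\newcommand{\mU}{\mathbf{U}}
\newcommand{\mV}{\mathbf{V}}\newcommand{\mY}{\mathbf{Y}}
\newcommand{\mPhi}{\mathbf{\Phi}}

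\title{Nested Dissection Without Coefficient Growth:\\
Counting Planar Perfect Matchings in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the bit complexity of exact determinants of matrices with small separators. The best-known example is the Fisher--Kasteleyn--Temperley algorithm for counting the perfect matchings of a planar graph. Nested dissection evaluates its determinant with $\tO(n^{\omega/2})$ arithmetic operations, but on numbers of $\Theta(n)$ bits. The resulting running time is $\tO(n^{1+\omega/2})$, which would be quadratic even if $\omega=2$.

We give the first subquadratic algorithm. It uses $\tO(n^{(\omega+1)/2})=O(n^{1.63})$ bit operations. More generally, we compute the determinant of an integer matrix with small entries and treewidth $k$ in $\tO(nk^{\omega-1})$ \emph{bit} operations, which is the number of \emph{arithmetic} operations that elimination needs. Within $O(n^{1.63})$ we also count the spanning trees of a planar graph, sample an exactly uniform perfect matching, and compute the characteristic polynomial of a planar matrix over any field.

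The idea comes from the dynamic Frobenius form of van den Brand, Karczmarz and Patel, who describe the effect of a rank-$k$ update by a companion matrix and thin generators. A separator is a rank-$k$ update of a block-diagonal matrix. We construct companion matrices and generators over the integers, and use them so that no Schur complement is ever written down.
\end{abstract}

\tableofcontents

\section{Introduction}

Several classical counting problems are solved by one sparse determinant. Kirchhoff's theorem counts spanning trees with a minor of the Laplacian. Fisher, Kasteleyn and Temperley \cite{TF61,Kas67} count the perfect matchings of a planar graph with a signed adjacency matrix, and their method underlies the planar Ising model and holographic algorithms \cite{Val08}. For a planar graph on $n$ vertices, both the input and the answer have $\tO(n)$ bits. We ask how long it takes to compute the answer exactly.

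Quadratic time is the natural benchmark here. An algorithm that performs even one operation per vertex at the precision of the answer already spends $n^2$ bit operations. To our knowledge, no algorithm has gone below this bound.

\paragraph{Nested Dissection}
The standard approach is nested dissection \cite{Geo73,LRT79}. It removes a separator of $O(\sqrt n)$ vertices, eliminates the two sides recursively, and finishes with a dense matrix on the separator. This takes $\tO(n^{\omega/2})$ arithmetic operations, where $\omega$ is the exponent of matrix multiplication. The assumptions of symmetry and definiteness were later removed \cite{MS06,Yus08,AY13}.

The operands, however, grow to $\Theta(n)$ bits. Counting planar perfect matchings in this way takes $\tO(n^{1+\omega/2})$ bit operations \cite{Yus12}. Faster matrix multiplication cannot make this subquadratic, because the dense matrix on the top separator has $\Theta(n)$ entries of $\Theta(n)$ bits each. Chinese remaindering splits the same amount of data among $\widetilde\Theta(n)$ primes. The characteristic polynomial has the same problem, with degrees in place of bit lengths.

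For dense matrices, the corresponding loss was removed by Storjohann \cite{Sto05}. He computes an integer determinant in $\tO(n^\omega)$ bit operations rather than $\tO(n^{\omega+1})$. His algorithm does not benefit from separators, so one could so far exploit the separators or avoid the growth of the numbers, but not both.

\paragraph{Implicit Schur Complements}
We do both, by changing what a piece of the graph reports to its parent. Our starting point is a result on dynamic algorithms. Van den Brand, Karczmarz and Patel \cite{BKP26} showed that a rank-$k$ update of a generic $N\times N$ companion matrix changes its Frobenius basis by a Toeplitz-like matrix. That matrix is dense, but it has generators of size $O(kN)$, and these can be found in $\tO(k^{\omega-1}N)$ field operations.

Joining two pieces along a separator of size $k$ is also an update of rank $O(k)$. This suggests that a piece with $N$ vertices should report a companion matrix and two thin generators, of total size $\tO(kN)$, instead of a Schur complement of size $k^2N$. We show that this can be done over the integers, and with no genericity assumption.

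\subsection{Our Results}

The \emph{graph} of an $n\times n$ matrix $\mA$ has an edge $ij$, $i\ne j$, if $\mA_{i,j}\neq0$ or $\mA_{j,i}\ne0$. Numerical exponents below use the recent bound $9/4$ for matrix multiplication \cite{Ope26,ABZ26,Pas26}. The older bound $2.372$ \cite{ADW25} gives $1.69$ in place of $1.63$.

\paragraph{Integer Determinants} The main theorem is the following.

\begin{theorem}\label{thm:int}
Let $\mA\in\Z^{n\times n}$ have entries of absolute value at most $W\ge2$, and suppose that a tree decomposition of its graph of width less than $k$ is given. A randomized algorithm computes $\det\mA$ in an expected
\[
\tO(nk^{\omega-1}\log W)
\]
bit operations. If the graph is planar or excludes a fixed minor, no decomposition is needed and the bound is $\tO(n^{(\omega+1)/2}\log W)$. The only possible error is to report $0$ for a nonsingular matrix, and it has probability at most $n^{-c}$ for any chosen constant $c$.
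\end{theorem}

For small entries, this is the cost of running the best dense algorithm on $n/k$ unrelated $k\times k$ blocks. At $k=n$ it is Storjohann's bound. Elimination with explicit Schur complements costs $\tO(nk^\omega)$ bit operations even along a balanced decomposition, so we save a factor of $k$. The bound is subquadratic also for three-dimensional grids, where $k=O(n^{2/3})$ gives $O(n^{1.84})$.

\begin{table}[t]
\centering
\begin{tabular}{l|l|l}
Problem on planar inputs & Earlier bound & This paper\\\hline
Counting perfect matchings & $n^{1+\omega/2}\approx n^{2.13}$ \cite{Yus12} & $n^{1.63}$\\
Counting spanning trees & $n^{1+\omega/2}\approx n^{2.13}$ \cite{LRT79} & $n^{1.63}$\\
Integer determinant & $n^{1+\omega/2}\approx n^{2.13}$ \cite{Yus08,AY13} & $n^{1.63}$\\
Exactly uniform perfect matching & at least $n^2$ \cite{Wil97} & $n^{1.63}$\\
Characteristic polynomial over a field & $n^2$, generic matrices \cite{Wie86} & $n^{1.63}$, all matrices
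\end{tabular}
\caption{Bit operations, except for the last row, which counts field operations. Earlier arithmetic bounds are charged for exact arithmetic. Logarithmic factors are omitted.}
\end{table}

\paragraph{Counting and Sampling} For planar graphs we obtain the following.

\begin{corollary}\label{cor:count}
The numbers of perfect matchings and of spanning trees of an $n$-vertex planar graph can be computed exactly, with high probability, in an expected $\tO(n^{(\omega+1)/2})$ bit operations. For spanning trees this extends to graphs that exclude a fixed minor.
\end{corollary}

Wilson \cite{Wil97} samples a planar perfect matching with $O(n^{3/2})$ arithmetic operations, which in exact arithmetic again act on $\Theta(n)$-bit numbers. Our representation also supports the conditioning that a sampler needs.

\begin{theorem}\label{thm:sample}
Given an $n$-vertex planar graph that has a perfect matching, one can sample an exactly uniform perfect matching in an expected $\tO(n^{(\omega+1)/2})$ bit operations.
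\end{theorem}

\paragraph{Characteristic Polynomials}
The analogue of Theorem~\ref{thm:int} for polynomials is easier. It follows from our framework and known algorithms for kernel bases, although we have not seen it stated.

\begin{theorem}\label{thm:poly}
Let $\F$ be a field, and let $\mA\in\F[x]^{n\times n}$ have degree at most $d\ge1$. Given a tree decomposition of its graph of width less than $k$, a randomized algorithm computes $\det\mA$ in $\tO(nk^{\omega-1}d)$ field operations. For graphs that are planar or exclude a fixed minor, the bound is $\tO(n^{(\omega+1)/2}d)$. The error guarantee is that of Theorem~\ref{thm:int}.
\end{theorem}

The case $d=1$ includes the characteristic polynomial. Another consequence concerns exact matching, where some edges are red and a perfect matching with a prescribed number of red edges is wanted.

\begin{corollary}\label{cor:exact}
In a planar graph with red edges, we can find with high probability all $r$ such that some perfect matching has exactly $r$ red edges, in $\tO(n^{(\omega+1)/2})$ bit operations. We can count these matchings for all $r$ in an expected $\tO(n^{(\omega+3)/2})$ bit operations.
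\end{corollary}

The earlier bound for the counting version is $\tO(n^{2+\omega/2})$ \cite{Yus12}.

\subsection{Further Related Work}

Fomin et al.\ \cite{FLP18} compute determinants of treewidth-$k$ matrices in $O(k^3n)$ field operations. Characteristic polynomials were studied by Reif \cite{Rei01} for separable matrices, with at least quadratic work, and by F\"urer \cite{Fur14} for trees, with nearly linear work. Curticapean and Wang \cite{CW26} give a lower bound for planar matching counting in terms of dense determinants. We do not claim that the exponent $(\omega+1)/2$ is optimal for planar graphs.

We do not use any theorem of \cite{BKP26} as a black box. Our main subroutine is Storjohann's outer product adjoint formula \cite{Sto15}, as computed by Birmpilis, Labahn and Storjohann \cite{BLS23}. Splitting long entries into digits at the price of a larger dimension is known as partial linearization \cite{GSSV12,BLS23}. The trade-off between the index of an invariant factor and its length goes back at least to \cite{EGV00}. Our damping of the boundary is an algebraic version of the impedance conditions used in numerical direct solvers \cite{GBM15}.

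\section{Preliminaries}

\paragraph{Complexity}
Fix $\omega>2$ such that $m\times m$ matrices can be multiplied with $O(m^\omega)$ operations over the integers and over the fields in use. Logarithms are in base 2. The notation $\tO$ hides factors polylogarithmic in the input size. We use nearly linear algorithms for integer and polynomial multiplication, division, gcds, square roots, simultaneous reduction and Chinese remaindering \cite{GG13}. For rational matrices, $\equiv$ means that the difference is an integer matrix.

\paragraph{Dissections}
We work with the following form of a separator hierarchy, for $k=O(n)$.

\begin{definition}\label{def:diss}
A \emph{$k$-dissection} of an $n$-vertex graph is a rooted binary tree of height $O(\log n)$ with $O(n/k)$ nodes. Each node $t$ has vertex sets $S_t\subseteq X_t$ with $|S_t|\le k$. At the root, $X_t$ contains all vertices. At a leaf, $S_t=X_t$. If $t$ has children $t_1,t_2$, then $X_t$ is the disjoint union of $S_t,X_{t_1},X_{t_2}$, and no edge joins $X_{t_1}$ to $X_{t_2}$.
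\end{definition}

\begin{lemma}\label{lem:diss}
A tree decomposition of width less than $k$ yields an $O(k)$-dissection in $\tO(nk)$ time. For a graph that is planar or excludes a fixed minor, an $O(\sqrt n)$-dissection can be found in $\tO(n^{3/2})$ time.
\end{lemma}

\begin{proof}
In both cases, any vertex set $X$ can be split by at most $k$ vertices into two nonadjacent parts of size at most $2|X|/3$. In the first case, restrict the decomposition to $X$, contract redundant bags, and take a centroid bag. This costs $\tO(k|X|)$ time, starting from the decomposition of the parent set. In the second case, use the separator algorithms of \cite{LT79,AST90}, with $k=O(\sqrt n)$ and time $O(|X|^{3/2})$.

Split recursively while $|X|>6k$. Each part then has at least $|X|/3-k>k$ vertices. Hence there are $O(n/k)$ leaves, and the height is $O(\log n)$.
\end{proof}

\paragraph{Dense Subroutines}
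We use two results on dense matrices. The first is the Smith form algorithm of \cite{BLS23} together with the application given there to the fractional part of the inverse.

\begin{lemma}[Outer product adjoint formula \cite{BLS23}]\label{lem:smith}
Let $\mM\in\Z^{m\times m}$ be nonsingular with entries of at most $a$ bits. A Las Vegas algorithm computes, in an expected $\tO(m^\omega a)$ bit operations, positive integers $s_1,\dots,s_m$ and vectors $u_j,v_j\in\{0,\dots,s_j-1\}^m$ such that
\[
s_{j+1}\mid s_j,\qquad \prod_{j}s_j=|\det\mM|,\qquad \mM^{-1}\equiv\sum_{j=1}^m\frac{u_jv_j^\top}{s_j}.
\]
\end{lemma}

For a polynomial matrix, let $\xi_i$ be the largest degree in row $i$, with $\xi_i=0$ for a zero row. We call $\xi=\sum_i\xi_i$ its \emph{weight}.

\begin{lemma}[Kernel bases and determinants \cite{ZLS12,LNZ17}]\label{lem:kernel}
Let a $p\times q$ matrix over $\F[x]$, $p\ge q$, have weight $\xi$. In $\tO(p^{\omega-1}(\xi+p))$ field operations one can compute a matrix $\mN$ whose rows are a basis of its left kernel and satisfy $\sum_j\max_i(\deg\mN_{j,i}+\xi_i)\le\xi$. If $p=q$, its determinant can be computed within the same bound.
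\end{lemma}

\section{Technical Overview}

This section sketches Theorem~\ref{thm:int} for small entries. Section~\ref{sec:ov1} explains what should replace a Schur complement. Section~\ref{sec:ov2} describes two obstacles to this plan and how we get past them.

\subsection{Companion Matrices and Generators}\label{sec:ov1}

\paragraph{The bottleneck:}
Consider a piece of the graph with $N$ vertices, of which $k$ form its boundary. The rest of the graph sees the piece through a $k\times k$ matrix $\mG$, the boundary block of its inverse. The entries of $\mG$ are fractions of $\tO(N)$ bits. For $N=n$ and $k=\sqrt n$, there are $n^2$ bits in total.

\paragraph{The picture over a field:}
Suppose the piece is $x\mI-\mA$ for a matrix $\mA$ that is similar to a companion matrix $\mC$. Then
\[
\mG=\mU(x\mI-\mC)^{-1}\mV,
\]
where $\mU$ consists of $k$ rows of the change of basis and $\mV$ of $k$ columns of its inverse. Only $O(kN)$ field elements appear. The rank-$k$ update of \cite{BKP26} computes with descriptions of exactly this size, which is where the bound $\tO(k^{\omega-1}N)$ originates.

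\paragraph{The picture over the integers:}
The analogue of a single companion block is $\mG\equiv uv^\top/s$, where $s$ and the entries of $u,v$ have $\tO(N)$ bits. Take a base $\beta=2^b$ with $b=\tO(N/k)$, so that $s$ has about $k$ digits. These digits form the last column of a companion-like matrix $\mD$ with $|\det\mD|=s$. The digits of $v$ and of $u/s$ give generators $\mV$ and $\mU$ with $\mG\equiv\mU\mD^{-1}\mV$.

All three matrices have about $k$ rows and columns and $O(b)$-bit entries. Together they form a small integer \emph{gadget} that can stand in for the piece in any determinant. To join two pieces, we glue their gadgets and compress the result again. This is a dense computation in dimension $\tO(k)$ on $\tO(N/k)$-bit numbers, so it costs $\tO(k^{\omega-1}N)$.

\subsection{Two Obstacles}\label{sec:ov2}

\paragraph{The integer part:}
The congruence above determines $\mG$ only up to an integer matrix. If the piece is ill-conditioned, that matrix can itself have $k^2$ entries of $N$ bits. The piece may even be singular.

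We therefore embed the input in a skew-symmetric matrix, and add the identity on the boundary of each piece before inverting. This makes every piece invertible and forces all entries of $\mG$ into $[-1,1]$. The added identity is subtracted again inside the gadget, so nothing is approximated.

\paragraph{Many invariant factors:}
One companion block need not suffice. If we kept a block for every invariant factor, the dimension could double at each level. We keep only the largest $\tau k$ factors, for $\tau=\Theta(\log n)$. All others divide one short number $\sigma$, so they merge with the integer part into a single matrix with denominator $\sigma$.

This inflates the determinant of the gadget by a known factor. Its bit length grows by a factor of at most $1+1/\tau$ per level, and thus by a constant factor overall.

\section{Gadgets}\label{sec:gadgets}

This section makes precise when one matrix can replace another. The notion is close to Valiant's matchgates \cite{Val08}. Matrices are over $\mathbb Q$ or $\F(x)$, both of which are infinite fields.

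\begin{definition}
A \emph{gadget} on a set $T$ of \emph{terminals} is a square matrix $\mQ$ whose rows and columns are indexed by $T$ and a disjoint set of \emph{private} indices. For a $T\times T$ matrix $\mY$, let $\mQ+\mY$ be obtained by adding $\mY$ to the terminal block. A gadget $\mQ'$ on $T$ \emph{mimics $\mQ$ with factor $\kappa\ne0$} if
\[
\det(\mQ'+\mY)=\kappa\det(\mQ+\mY)\qquad\text{for all }\mY.
\]
The \emph{gluing} $\mQ\boxplus\mR$ of two gadgets on $T$ keeps their private indices disjoint and adds their terminal blocks.
\end{definition}

Mimicking is transitive, and factors multiply. It is preserved when some terminals are declared private, since this only restricts $\mY$. A $T\times T$ matrix is a gadget with no private indices.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\mQ,\mQ',\mR$ be gadgets on $T$. If $\mQ'$ mimics $\mQ$ with factor $\kappa$, then $\mQ'\boxplus\mR$ mimics $\mQ\boxplus\mR$ with factor $\kappa$. If $\det(\mQ+\mY)=0$ for all $\mY$, then $\det(\mQ\boxplus\mR)=0$.
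\end{lemma}

\begin{proof}
Both claims are polynomial identities in the entries of $\mR$. So we may assume that the private block $\mR_{Z,Z}$ of $\mR$ is invertible. Eliminating this block gives
\[
\det(\mQ\boxplus\mR+\mY)=\det\mR_{Z,Z}\cdot\det\big(\mQ+(\mY+\mR_{T,T}-\mR_{T,Z}\mR_{Z,Z}^{-1}\mR_{Z,T})\big),
\]
and the same holds for $\mQ'$. Both claims follow.
\end{proof}

Let $\mI_T$ be the $T\times T$ identity. If $\mM=\mQ+\mI_T$ is invertible, we call $\mG=(\mM^{-1})_{T,T}$ the \emph{response} of $\mQ$. The matrix determinant lemma gives
\begin{equation}\label{eq:response}
\det(\mQ+\mY)=\det\mM\cdot\det\big(\mI_T+(\mY-\mI_T)\mG\big).
\end{equation}

\begin{lemma}[Bounded response]\label{lem:bounded}
Let $\mK$ be a skew-symmetric rational gadget whose private columns are linearly independent, and let $\mQ$ mimic $\mK$. Then $\mQ+\mI_T$ is invertible, and all entries of the response of $\mQ$ lie in $[-1,1]$.
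\end{lemma}

\begin{proof}
First consider $\mK$ itself. Let $(\mK+\mI_T)z=y$, where $y$ is supported on $T$. Since $z^\top\mK z=0$, we have $\|z_T\|_2^2=z_T^\top y_T$, and therefore $\|z_T\|_2\le\|y\|_2$. If $y=0$, then $z_T=0$ and $\mK z=0$, so $z=0$ by independence. Thus $\mK+\mI_T$ is invertible. Taking unit vectors for $y$ bounds the response.

Now $\det(\mQ+\mI_T)=\kappa\det(\mK+\mI_T)\ne0$. By \eqref{eq:response}, the polynomial $\det(\mI_T+(\mY-\mI_T)\mG)$ is the same for both gadgets. Its linear part in $\mY-\mI_T$ determines $\mG$, so the two responses are equal.
\end{proof}

\paragraph{Gadgets of a dissection}
Let $\mA$ be a matrix and $T_0$ a set of at most $k$ indices. Take a $k$-dissection, of height $h$, of the graph of $\mA$ with $T_0$ removed. We have $T_0=\emptyset$ everywhere except in Section~\ref{sec:sample}. Let $\partial_t$ be the union of $T_0$ and the sets $S_{t'}$ over the proper ancestors $t'$ of $t$. Every neighbor of $X_t$ lies in $X_t\cup\partial_t$, and
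\[
|S_t\cup\partial_t|\le w:=(h+2)k=\tO(k).
\]

Let $\mA_t$ and $\mF_t$ be the principal submatrices of $\mA$ on $X_t\cup\partial_t$ and $S_t\cup\partial_t$, respectively, with the $\partial_t\times\partial_t$ block set to zero. We regard $\mA_t$ as a gadget on $\partial_t$. At a leaf, $\mA_t=\mF_t$. Otherwise both children have terminal set $S_t\cup\partial_t$, and
\begin{equation}\label{eq:recursion}
\mA_t=\mA_{t_1}\boxplus\mA_{t_2}+\mF_t.
\end{equation}
Finally, let $\nu_t$ be the number of nodes in the subtree of $t$. Each node has at most $h+1$ ancestors, counting itself, so
\begin{equation}\label{eq:nu}
\sum_t\nu_t=\tO(n/k).
\end{equation}

\section{Compressing a Gadget}

The main result of this section replaces an integer gadget by a small one. The size of the output depends on the number of terminals and on the determinant. It does not depend on the dimension or the entries of the input.

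\begin{theorem}[Integer compression]\label{thm:compress}
Let $\mQ$ be an $m\times m$ integer gadget on $T$ with entries of at most $a$ bits. Suppose that $\mM=\mQ+\mI_T$ is invertible and that the response has entries in $[-1,1]$. Let $w,\tau,b$ be positive integers with
\[
|T|\le w,\qquad \log|\det\mM|\le wb,\qquad 2^b\ge8\tau w.
\]
A Las Vegas algorithm computes an integer gadget $\mQ'$ that mimics $\mQ$ with a factor $\kappa$, such that
\begin{enumerate}
\item $\mQ'$ has dimension at most $(\tau+4)w$ and entries of absolute value at most $2^{3b}$, and
\item $|\kappa|\le|\det\mM|^{1/\tau}$.
\end{enumerate}
It also returns $|\kappa|$ as a fraction of $O(wb)$ bits. The expected cost is $\tO((m+\tau w)^\omega(a+b))$ bit operations.
\end{theorem}

\paragraph{Section outline:}
Section~\ref{sec:companion} handles one invariant factor, and Section~\ref{sec:compress} combines the factors to prove Theorem~\ref{thm:compress}. Section~\ref{sec:polycompress} gives the version for polynomials.

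\subsection{Integer Companion Matrices}\label{sec:companion}

\begin{lemma}\label{lem:companion}
Let $s\ge1$ and $u,v\in\{0,\dots,s-1\}^T$. Let $\beta=2^b$, let $\ell=\lfloor\log_\beta s\rfloor+1$, and suppose $\beta\ge4\ell$. In $\tO(|T|\ell b+\ell^2 b)$ bit operations we can compute integer matrices $\mU,\mD,\mV$, of sizes $|T|\times\ell$, $\ell\times\ell$ and $\ell\times|T|$, such that
\[
|\det\mD|=s,\qquad \mU\mD^{-1}\mV\equiv uv^\top/s.
\]
All entries of $\mU$, $\mD$, $\mV$ and $\mU\mD^{-1}\mV$ have absolute value at most $\ell\beta$.
\end{lemma}

\begin{proof}
Write $s=\sum_{j=0}^{\ell-1}c_j\beta^j$ with digits $0\le c_j<\beta$, and define
\[
\mD=\begin{bmatrix}
\beta&&&c_0\\
-1&\ddots&&c_1\\
&\ddots&\beta&\vdots\\
&&-1&c_{\ell-1}
\end{bmatrix},
\qquad \pi=(1,\beta,\dots,\beta^{\ell-1}).
\]
For $\ell=1$ this means $\mD=(s)$. We have $\pi\mD=(0,\dots,0,s)$. Replacing the first row of $\mD$ by $\pi\mD$ preserves the determinant. Expanding along that row leaves a triangular minor with diagonal entries $-1$. Hence $|\det\mD|=s$.

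\paragraph{Generators}
Let column $i$ of $\mV$ hold the base-$\beta$ digits of $v_i$, so that $\pi\mV=v^\top$. For $0\le j<\ell$, let $\mPhi_{i,j}\in[0,1)$ be the fractional part of $u_i\beta^j/s$. Thus $\mPhi\equiv u\pi/s$. Set $\mU=\mPhi\mD$. This is an integer matrix, because
\[
\mPhi\mD\equiv u\pi\mD/s=u\,(0,\dots,0,1).
\]
Moreover,
\[
\mU\mD^{-1}\mV=\mPhi\mV\equiv u\pi\mV/s=uv^\top/s.
\]
In every column of $\mD$ and of $\mV$, the absolute values sum to at most $\ell\beta$. This bounds the entries of $\mPhi\mD$ and $\mPhi\mV$.

\paragraph{Time Complexity}
We do not compute $\mPhi$ exactly. For each $i$, one division gives the first $\ell+1$ base-$\beta$ digits of $u_i/s$ after the radix point. The digits in positions $j+1$ and $j+2$ determine $\mPhi_{i,j}$ up to an error below $\beta^{-2}$. Multiplying this approximate row by $\mD$, which has $O(\ell)$ nonzero entries, gives row $i$ of $\mU$ with error below $\ell\beta\cdot\beta^{-2}\le1/4$. Rounding recovers the row exactly. Each row costs $\tO(\ell b)$.
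\end{proof}

\subsection{Combining the Invariant Factors}\label{sec:compress}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
Let $\mG$ be the response of $\mQ$, and put $\beta=2^b$ and $r=\tau w$. Apply Lemma~\ref{lem:smith} to $\mM$ and restrict the vectors to $T$. This gives $\mG\equiv\sum_ju_jv_j^\top/s_j$. For $j>m$, set $s_j=1$ and $u_j=v_j=0$.

\paragraph{Large factors}
Apply Lemma~\ref{lem:companion} to $(s_j,u_j,v_j)$ for $j=1,\dots,r$. Since $\sum_j\log s_j\le wb$, the dimensions $\ell_j$ satisfy
\[
\ell_j\le w+1\le\beta/4,\qquad \sum_{j\le r}\ell_j\le r+w=(\tau+1)w.
\]
In particular, the lemma applies. Let $\mD_0$ be block diagonal with the blocks $\mD_j$. Form $\mU_0$ by placing the $\mU_j$ side by side, and $\mV_0$ by stacking the $\mV_j$. Then
\[
\mU_0\mD_0^{-1}\mV_0\equiv\sum_{j\le r}u_jv_j^\top/s_j,
\]
and the entries of this product have absolute value at most $(\tau+1)w\beta$.

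\paragraph{Small factors and the integer part}
Let $\sigma=s_{r+1}$. We have $\sigma^{r}\le s_1\cdots s_r\le|\det\mM|$, and so
\begin{equation}\label{eq:sigma}
\sigma^w\le|\det\mM|^{1/\tau},\qquad\sigma\le\beta.
\end{equation}
Every $s_j$ with $j>r$ divides $\sigma$. Therefore
\[
\mE:=\sigma\,(\mG-\mU_0\mD_0^{-1}\mV_0)
\]
is an integer matrix. Because $\mG$ has entries in $[-1,1]$, the entries of $\mE$ have absolute value at most $\beta(1+(\tau+1)w\beta)\le\beta^3$. We now have an exact representation
\[
\mG=\mU\mD^{-1}\mV,\qquad\text{where}\quad
\mU=[\,\mE\mid\mU_0\,],\quad
\mD=\begin{bmatrix}\sigma\mI_T&0\\0&\mD_0\end{bmatrix},\quad
\mV=\begin{bmatrix}\mI_T\\\mV_0\end{bmatrix}.
\]

\paragraph{The new gadget}
Define
\[
\mQ'=\begin{bmatrix}-\mI_T&\mI_T&0\\-\mI_T&0&\mU\\0&-\mV&\mD\end{bmatrix},
\]
with the first block as terminals. Its dimension is at most $3w+(\tau+1)w$, and its entries are bounded by $\beta^3$. Eliminating $\mD$ gives
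\[
\det(\mQ'+\mY)=\det\mD\cdot\det\begin{bmatrix}\mY-\mI_T&\mI_T\\-\mI_T&\mG\end{bmatrix}
=\det\mD\cdot\det\big(\mI_T+(\mY-\mI_T)\mG\big).
\]
For the second equality, add the first block column, multiplied by $\mG$ on the right, to the second. By \eqref{eq:response}, $\mQ'$ mimics $\mQ$ with factor $\kappa=\det\mD/\det\mM$. Finally,
\[
|\kappa|=\frac{\sigma^{|T|}s_1\cdots s_r}{s_1\cdots s_m}\le\sigma^w\le|\det\mM|^{1/\tau}
\]
by \eqref{eq:sigma}. This also expresses $|\kappa|$ as a fraction of $O(wb)$ bits.

\paragraph{Time Complexity}
Lemma~\ref{lem:smith} costs $\tO(m^\omega a)$, and the companion blocks cost $\tO(\tau w^2b)$ in total. It remains to compute $\mE$ without writing down $\mG$.

The number $\det\mM$ has at most $wb$ prime divisors. Reduce it modulo the first $wb+3b+2$ primes, in $\tO(wb)$ time, and select $3b+2$ primes that do not divide it. Since $\det\mD_0$ divides $\det\mM$, both $\mM$ and $\mD_0$ are invertible modulo these primes. Reduce all entries modulo the selected primes simultaneously, and evaluate the definition of $\mE$ modulo each prime with $O((m+\tau w)^\omega)$ field operations. The product of the primes exceeds $2\beta^3$, so Chinese remaindering recovers $\mE$. The total is $\tO((m+\tau w)^\omega(a+b))$.
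\end{proof}

\subsection{Polynomial Gadgets}\label{sec:polycompress}

Over $\F[x]$, a kernel basis provides thin generators directly.

\begin{lemma}\label{lem:polycompress}
Let $\mQ$ be an $m\times m$ gadget on $T$ over $\F[x]$, of weight $\xi$, with $m=\tO(n)$. A randomized algorithm using $\tO(m^{\omega-1}(\xi+m))$ field operations either reports that $\det(\mQ+\mY)$ vanishes identically, or returns a gadget $\mQ'$ that mimics $\mQ$. The gadget $\mQ'$ has dimension $2|T|$, weight at most $\xi$, and constant terminal rows. Its factor is returned as a fraction of polynomials of degree $\tO(\xi+m)$. A false report has probability at most $n^{-c}$, for any chosen constant $c$.
\end{lemma}

\begin{proof}
Fix a set of more than $2|T|$ polynomials with $0/1$ coefficients and degree $O(\log m)$. Draw the entries of $\mY_0$ from this set and compute $\det(\mQ+\mY_0)$ by Lemma~\ref{lem:kernel}. The polynomial $\det(\mQ+\mY)$ has degree at most $|T|$ in the entries of $\mY$. If it is nonzero, the Schwartz--Zippel lemma gives $\det(\mQ+\mY_0)\ne0$ with probability at least $1/2$. Report vanishing after $O(\log n)$ failed trials.

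Otherwise the private columns of $\mQ$ are independent. Order the terminals first, and let $\mP=[\,\mI_T\mid0\,]$ have $m$ columns. Compute by Lemma~\ref{lem:kernel} a left kernel basis $[\,\mN\mid\mN_0\,]$ of $\left[\begin{smallmatrix}\mQ\\-\mP\end{smallmatrix}\right]$. Thus $\mN\mQ=[\,\mN_0\mid0\,]$. The rows of $\mN$ form a basis of the left kernel of the private columns, so there are $|T|$ of them. Let $\mN_1$ consist of the terminal columns of $\mN$. Then
\[
\mN(\mQ+\mY)=[\,\mN_0+\mN_1\mY\mid0\,].
\]
Complete $\mN$ to an invertible matrix over $\F(x)$. Its product with $\mQ+\mY$ is block triangular, and the second diagonal block does not depend on $\mY$. Hence $\det(\mQ+\mY)=\rho\det(\mN_0+\mN_1\mY)$ for some $\rho\in\F(x)$, and $\mY_0$ shows that $\rho\ne0$. Define
\[
\mQ'=\begin{bmatrix}0&-\mI_T\\\mN_0&\mN_1\end{bmatrix},
\qquad\text{so that}\qquad
\det(\mQ'+\mY)=\det(\mN_0+\mN_1\mY).
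\]
This gadget mimics $\mQ$, and it has weight at most $\xi$ by the degree bound in Lemma~\ref{lem:kernel}. Its factor is $\det(\mQ'+\mY_0)/\det(\mQ+\mY_0)$, which takes one more determinant.
\end{proof}

\section{Determinant Algorithms}

We now prove Theorems~\ref{thm:poly} and~\ref{thm:int}. By Lemma~\ref{lem:diss}, it suffices to prove the bounds in terms of $k$ when a $k$-dissection is given.

Both algorithms process the dissection from the leaves upward. At node $t$ they form
\begin{equation}\label{eq:merge}
\mQ_t=\mQ'_{t_1}\boxplus\mQ'_{t_2}+\mF_t\qquad(\mQ_t=\mF_t\text{ at a leaf}),
\end{equation}
declare $S_t$ private, and compress $\mQ_t$ to a gadget $\mQ'_t$ on $\partial_t$ with some factor $\kappa_t$. By \eqref{eq:recursion}, Lemma~\ref{lem:glue} and induction, $\mQ_t$ mimics $\mA_t$ with factor $\gamma_{t_1}\gamma_{t_2}$, and $\mQ'_t$ mimics $\mA_t$ with factor
\[
\gamma_t=\gamma_{t_1}\gamma_{t_2}\kappa_t.
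\]
At a leaf, we read $\gamma_{t_1}\gamma_{t_2}$ as $1$.

\subsection{Polynomial Matrices}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Compress with Lemma~\ref{lem:polycompress}, and output $0$ if any call reports vanishing. A true report at $t$ means that $\det(\mA_t+\mY)$ vanishes identically. Since $\mA$ is the gluing of $\mA_t$ with the principal submatrix outside $X_t$, Lemma~\ref{lem:glue} then gives $\det\mA=0$. A union bound over the nodes handles false reports.

If no call reports vanishing, the compressed gadget at the root is the empty matrix, of determinant $1$. Hence $\det\mA=\prod_t\kappa_t^{-1}$.

\paragraph{Time Complexity}
The gadget $\mQ_t$ has dimension at most $3w$. Its weight exceeds the combined weight of $\mQ'_{t_1}$ and $\mQ'_{t_2}$ by at most $dw$, so it is at most $dw\nu_t$ by induction. Node $t$ therefore costs $\tO(w^\omega d\nu_t)$. By \eqref{eq:nu}, the sum is $\tO(nk^{\omega-1}d)$. The fractions $\kappa_t$ have total degree $\tO(nd)$, so two product trees and one division finish the computation.
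\end{proof}

\subsection{Integer Matrices}

We first treat skew-symmetric matrices. We allow terminals at the root, since the sampler will need them.

\begin{lemma}\label{lem:skew}
Let $\mK\in\Z^{n\times n}$ be skew-symmetric and nonsingular, with entries bounded by $W\ge2$. Let $|T_0|\le k$, and let a $k$-dissection of its graph with $T_0$ removed be given. In an expected $\tO(nk^{\omega-1}\log W)$ bit operations, a Las Vegas algorithm computes an integer gadget $\mQ$ that mimics $\mK$ on $T_0$ with a factor $\gamma$. The gadget has dimension $\tO(k)$ and entries of $\tO((n/k)\log W)$ bits. The algorithm returns $|\gamma|$ as a fraction of $\tO(n\log W)$ bits.
\end{lemma}

\begin{proof}
Use the notation of Section~\ref{sec:gadgets} with $\mA=\mK$. Put $\tau=h+1$ and $\lambda=\lceil\log\max(nW,8\tau w)\rceil$. At node $t$, apply Theorem~\ref{thm:compress} to $\mQ_t$ with parameters $w$, $\tau$ and
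\[
b_t=6\lambda\nu_t.
\]
Clearly $|\partial_t|\le w$ and $2^{b_t}\ge8\tau w$. We verify the other hypotheses by induction on the height. Write $\mM_t=\mQ_t+\mI_{\partial_t}$.

\paragraph{Bounded response}
The gadget $\mK_t$ is skew-symmetric. Its private columns are the columns $X_t$ of $\mK$ with only zero entries removed, so they are independent. Since $\mQ_t$ mimics $\mK_t$, Lemma~\ref{lem:bounded} shows that $\mM_t$ is invertible and that the response has entries in $[-1,1]$.

\paragraph{Bounded determinant}
The matrix $\mK_t+\mI_{\partial_t}$ has at most $w\nu_t+w\le2w\nu_t$ rows, each of norm at most $2^\lambda$. Hadamard's inequality gives
\[
\log|\det(\mK_t+\mI_{\partial_t})|\le H_t:=2\lambda w\nu_t.
\]
Note that $H_{t_1}+H_{t_2}\le H_t$. Let $h_t$ be the height of $t$, and let $g_t=(1+1/\tau)^{h_t}\le e$. We claim that
\begin{equation}\label{eq:inflation}
\log|\det\mM_t|\le g_tH_t,\qquad
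\log|\gamma_t|\le\big((1+1/\tau)g_t-1\big)H_t.
\end{equation}
The second inequality for the children gives $\log|\gamma_{t_1}\gamma_{t_2}|\le(g_t-1)H_t$. This also holds at a leaf, where both sides are zero. Since $\det\mM_t=\gamma_{t_1}\gamma_{t_2}\det(\mK_t+\mI_{\partial_t})$, the first inequality for $t$ follows.

In particular, $\log|\det\mM_t|\le eH_t\le wb_t$, so Theorem~\ref{thm:compress} applies. It gives $\log|\kappa_t|\le g_tH_t/\tau$. Adding this to the bound on $\log|\gamma_{t_1}\gamma_{t_2}|$ proves the second inequality of \eqref{eq:inflation}.

\paragraph{Output}
At the root, add the block $\mK_{T_0,T_0}$ to the compressed gadget. The result mimics $\mK$ with factor $\gamma=\prod_t\kappa_t$. It has dimension at most $(\tau+4)w=\tO(k)$, and its entries have $O(b_{\rm root})=\tO((n/k)\log W)$ bits.

\paragraph{Time Complexity}
By \eqref{eq:merge} and Theorem~\ref{thm:compress}, $\mQ_t$ has dimension at most $2(\tau+4)w$ and entries of $O(b_t)$ bits. Thus node $t$ costs $\tO(k^\omega\lambda\nu_t)$, and \eqref{eq:nu} gives the stated total. The fractions $|\kappa_t|$ have $\sum_tO(wb_t)=\tO(n\log W)$ bits together. We multiply them with product trees.
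\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
The integer $\det\mA$ has $O(n\log(nW))$ bits. So if it is nonzero, a random odd prime $p$ of $O(\log n+\log\log W)$ bits, with a suitable constant, divides it with probability at most $n^{-c}/2$. Compute $\det\mA\bmod p$ by Theorem~\ref{thm:poly} over $\F_p$, with error probability at most $n^{-c}/2$. If the result is zero, output $0$.

Otherwise $\mA$ is certainly nonsingular. Define
\[
\mK=\begin{bmatrix}0&\mA\\-\mA^\top&0\end{bmatrix},\qquad\text{so that}\qquad\det\mK=(\det\mA)^2.
\]
Replacing each index by its two copies turns the $k$-dissection into a $2k$-dissection for $\mK$. Apply Lemma~\ref{lem:skew} with $T_0=\emptyset$, and compute $|\det\mQ|$ by Lemma~\ref{lem:smith} in $\tO(k^\omega(n/k)\log W)$ bit operations. Then $|\det\mA|=\sqrt{|\det\mQ|/|\gamma|}$. The nonzero residue modulo the odd prime $p$ determines the sign.
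\end{proof}

\section{Graph Algorithms}

We use Kasteleyn's theorem \cite{Kas67} in the following form. The edges of a planar graph can be oriented, in linear time, so that all perfect matchings have the same sign in the Pfaffian of the skew-symmetric adjacency matrix $\mK$. With nonnegative edge weights, $\det\mK$ is therefore the square of the sum, over perfect matchings, of the product of their weights. Deleting an edge amounts to giving it weight zero.

\subsection{Counting}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Apply Theorem~\ref{thm:int} to $\mK$ and take a square root. For spanning trees, apply it to the Laplacian with one row and the corresponding column removed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
For counting, give red edges weight $2^{3n}$ and other edges weight $1$. There are fewer than $2^{3n}$ perfect matchings, so the required counts are the base-$2^{3n}$ digits of $\sqrt{\det\mK}$. Theorem~\ref{thm:int} applies with $\log W=3n$.

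For the decision problem, take an odd prime $p$ of sufficiently large polynomial size. Give each edge a random weight in $\F_p$, and multiply the red weights by $x$. The coefficient of $x^r$ in the Pfaffian is a polynomial of degree $n/2$ in the random weights. It is a nonzero polynomial exactly when a perfect matching with $r$ red edges exists. By the Schwartz--Zippel lemma, with high probability all such coefficients evaluate to nonzero values.

Theorem~\ref{thm:poly} computes the square of the Pfaffian. If the square is nonzero, divide it by its lowest-order term and take a power series square root. This gives the Pfaffian up to a known power of $x$ and a nonzero scalar, which suffices.
\end{proof}

\subsection{Sampling}\label{sec:sample}

As in \cite{Wil97}, we first choose the partners of the separator vertices and then recurse on the two sides. We organize the choices on the separator by divide and conquer, as is done for arborescences in \cite{CMN96}. Compression makes the dimension shrink with the number of vertices under consideration, while the entries grow in proportion.

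\begin{proof}[Proof of Theorem~\ref{thm:sample}]
First reduce the maximum degree to three by the usual vertex splitting. Replace a vertex of larger degree by a path $v'zv''$, give $v'$ two edges that are consecutive in the embedding, and give $v''$ the others. This preserves planarity and induces a bijection of perfect matchings. After all splits there are $N=O(n)$ vertices. Graphs of constant size are handled by enumeration.

Find a set $S$ of $\lceil3\sqrt N\rceil$ vertices that separates the graph into two parts of size at most $2N/3$ \cite{LT79}, padding the separator if necessary. For $U\subseteq S$, let $T(U)$ consist of $U$ and its neighbors in this graph. Thus $|T(U)|\le4|U|$. We will delete edges, and $\mK$ always denotes the Kasteleyn matrix of the current graph. It will remain nonsingular.

\paragraph{Choosing partners}
The procedure $\textsc{Choose}(U,\mQ)$ receives a gadget $\mQ$ that mimics $\mK$ on $T(U)$. It chooses a matching edge for every vertex in $U$ and deletes the other edges at that vertex. The first call has $U=S$, and its gadget comes from Lemma~\ref{lem:skew} with $T_0=T(S)$ and $k=O(\sqrt N)$.

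Suppose $U=\{v\}$. For each remaining edge $f$ at $v$, let $\mY_f$ be the $T(U)\times T(U)$ matrix whose addition deletes the other edges at $v$. Let $p_f$ be the fraction of the current perfect matchings that contain $f$. Then
\[
p_f^2=\frac{\det(\mK+\mY_f)}{\det\mK}=\frac{\det(\mQ+\mY_f)}{\det\mQ}.
\]
Compute the rational numbers $p_f$ exactly, and choose $f$ with probability $p_f$. The chosen edge lies in a perfect matching, so $\mK$ stays nonsingular.

If $|U|>1$, split $U$ into halves $U_1,U_2$. Restrict the terminals of $\mQ$ to $T(U_1)$, compress, and recurse on $U_1$. The resulting deletions form a matrix $\mY_1$ supported on $T(U_1)\times T(U_1)$, so $\mQ+\mY_1$ mimics the new $\mK$ on $T(U)$. Restrict its terminals to $T(U_2)$, compress, and recurse on $U_2$.

\paragraph{Compression parameters}
Since $\mK$ is skew-symmetric and nonsingular, Lemma~\ref{lem:bounded} supplies the response bound for every compression. Hadamard's inequality gives $|\det(\mK+\mI_T)|\le2^N$ for every $T$. Thus, if $\mQ$ mimics $\mK$ with factor $\gamma$, then
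\[
\log|\det(\mQ+\mI_T)|\le N+\log|\gamma|.
\]
Initially the right-hand side is at most some known $\Lambda=\tO(N)$. Put $\tau=\lceil\log|S|\rceil+1$. Adding deletions does not change $\gamma$, and by Theorem~\ref{thm:compress} each compression multiplies the right-hand side by at most $1+1/\tau$. Every gadget is obtained from the first by at most $\tau$ compressions, so the bound never exceeds $3\Lambda$.

For the compression to $T(U_i)$, we may therefore use $w=4|U_i|$ and $b=\lceil3\Lambda/w\rceil+\lceil\log(8\tau w)\rceil$. Consequently, a call on $U$ receives a gadget of dimension $\tO(|U|)$ with entries of $\tO(N/|U|)$ bits.

\paragraph{Correctness}
After each choice, the perfect matchings of the current graph are exactly the original ones that contain all chosen edges. So the edges at $S$ are drawn from their exact joint distribution. Remove their endpoints. What remains is a disjoint union of two planar graphs, each with a perfect matching and at most $2N/3$ vertices. Sampling in both independently completes a uniform perfect matching.

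\paragraph{Time Complexity}
A call with $|U|=1$ works with matrices of polylogarithmic dimension, and costs $\tO(N)$ by fraction-free elimination. Any other call costs $\tO(|U|^\omega\cdot N/|U|)$, apart from its two recursive calls. As $\omega>2$, the total for $S$ is $\tO(|S|^{\omega-1}N)=\tO(N^{(\omega+1)/2})$. This also bounds the cost of the first gadget.

At depth $i$ of the outer recursion, the graphs are disjoint and have at most $(2/3)^iN$ vertices each. The costs of the levels therefore form a geometric series, whose sum is $\tO(n^{(\omega+1)/2})$.
\end{proof}

\section*{AI Disclosure}
This paper, including its proofs, was written by an AI system.

\begin{thebibliography}{GSSV12}\small

\bibitem[ABZ26]{ABZ26} A.~Amanov, M.~van den Berg, and J.~Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

\bibitem[ADW+25]{ADW25} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou. More asymmetry yields faster matrix multiplication. In \emph{SODA}, 2025.

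\bibitem[AST90]{AST90} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for graphs with an excluded minor and its applications. In \emph{STOC}, 1990.

\bibitem[AY13]{AY13} N.~Alon and R.~Yuster. Matrix sparsification and nested dissection over arbitrary fields. \emph{J. ACM}, 60(4), 2013.

\bibitem[BKP26]{BKP26} J.~van den Brand, A.~Karczmarz, and A.~Patel. Dynamic distances without matrix inverse. arXiv:2610.28573, 2026.

\bibitem[BLS23]{BLS23} S.~Birmpilis, G.~Labahn, and A.~Storjohann. A fast algorithm for computing the Smith normal form with multipliers for a nonsingular integer matrix. \emph{J. Symbolic Comput.}, 116, 2023.

\bibitem[CMN96]{CMN96} C.~Colbourn, W.~Myrvold, and E.~Neufeld. Two algorithms for unranking arborescences. \emph{J. Algorithms}, 20(2), 1996.

\bibitem[CW26]{CW26} R.~Curticapean and J.~Wang. Planar perfect matching counting is as hard as determinants. arXiv:2606.03975, 2026.

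\bibitem[EGV00]{EGV00} W.~Eberly, M.~Giesbrecht, and G.~Villard. On computing the determinant and Smith form of an integer matrix. In \emph{FOCS}, 2000.

\bibitem[FLP+18]{FLP18} F.~Fomin, D.~Lokshtanov, M.~Pilipczuk, S.~Saurabh, and M.~Wrochna. Fully polynomial-time parameterized computations for graphs and matrices of low treewidth. \emph{ACM Trans. Algorithms}, 14(3), 2018.

\bibitem[F\"ur14]{Fur14} M.~F\"urer. Efficient computation of the characteristic polynomial of a tree and related tasks. \emph{Algorithmica}, 68(3), 2014.

\bibitem[GBM15]{GBM15} A.~Gillman, A.~Barnett, and P.-G.~Martinsson. A spectrally accurate direct solution technique for frequency-domain scattering problems with variable media. \emph{BIT}, 55, 2015.

\bibitem[Geo73]{Geo73} A.~George. Nested dissection of a regular finite element mesh. \emph{SIAM J. Numer. Anal.}, 10(2), 1973.

\bibitem[GG13]{GG13} J.~von zur Gathen and J.~Gerhard. \emph{Modern Computer Algebra}. Cambridge University Press, third edition, 2013.

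\bibitem[GSSV12]{GSSV12} S.~Gupta, S.~Sarkar, A.~Storjohann, and J.~Valeriote. Triangular $x$-basis decompositions and derandomization of linear algebra algorithms over $K[x]$. \emph{J. Symbolic Comput.}, 47(4), 2012.

\bibitem[Kas67]{Kas67} P.~Kasteleyn. Graph theory and crystal physics. In \emph{Graph Theory and Theoretical Physics}. Academic Press, 1967.

\bibitem[LNZ17]{LNZ17} G.~Labahn, V.~Neiger, and W.~Zhou. Fast, deterministic computation of the Hermite normal form and determinant of a polynomial matrix. \emph{J. Complexity}, 42, 2017.

\bibitem[LRT79]{LRT79} R.~Lipton, D.~Rose, and R.~Tarjan. Generalized nested dissection. \emph{SIAM J. Numer. Anal.}, 16(2), 1979.

\bibitem[LT79]{LT79} R.~Lipton and R.~Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 36(2), 1979.

\bibitem[MS06]{MS06} M.~Mucha and P.~Sankowski. Maximum matchings in planar graphs via Gaussian elimination. \emph{Algorithmica}, 45(1), 2006.

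\bibitem[Ope26]{Ope26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.

\bibitem[Pas26]{Pas26} R.~Pass. Matrix multiplication from polynomial packings: a constructive and elementary proof of $\omega\le9/4$. arXiv:2610.28627, 2026.

\bibitem[Rei01]{Rei01} J.~Reif. Efficient parallel computation of the characteristic polynomial of a sparse, separable matrix. \emph{Algorithmica}, 29, 2001.

\bibitem[Sto05]{Sto05} A.~Storjohann. The shifted number system for fast linear algebra on integer matrices. \emph{J. Complexity}, 21(4), 2005.

\bibitem[Sto15]{Sto15} A.~Storjohann. On the complexity of inverting integer and polynomial matrices. \emph{Comput. Complexity}, 24(4), 2015.

\bibitem[TF61]{TF61} H.~Temperley and M.~Fisher. Dimer problem in statistical mechanics---an exact result. \emph{Philos. Mag.}, 6(68), 1961.

\bibitem[Val08]{Val08} L.~Valiant. Holographic algorithms. \emph{SIAM J. Comput.}, 37(5), 2008.

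\bibitem[Wie86]{Wie86} D.~Wiedemann. Solving sparse linear equations over finite fields. \emph{IEEE Trans. Inform. Theory}, 32(1), 1986.

\bibitem[Wil97]{Wil97} D.~Wilson. Determinant algorithms for random planar structures. In \emph{SODA}, 1997.

\bibitem[Yus08]{Yus08} R.~Yuster. Matrix sparsification for rank and determinant computations via nested dissection. In \emph{FOCS}, 2008.

\bibitem[Yus12]{Yus12} R.~Yuster. Almost exact matchings. \emph{Algorithmica}, 63, 2012.

\bibitem[ZLS12]{ZLS12} W.~Zhou, G.~Labahn, and A.~Storjohann. Computing minimal nullspace bases. In \emph{ISSAC}, 2012.

\end{thebibliography}
\end{document}
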